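\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\bC}{\mathbf C}
\renewcommand{\d}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\dn}{\partial_{\mathtt n}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\q}{\mathfrak q}

\begin{document}

\title[The edge correction for $\beta<2$]{The edge density $\sqrt n$-correction for two-dimensional Coulomb systems at inverse temperature $\beta<2$}
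\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the determinantal Coulomb gas ($\beta=2$), Ameur found a formula for the $\sqrt n$-term of the 1-point function at the edge of the droplet. We prove such a formula for every $0<\beta<2$, where there is no correlation kernel, and for general non-radial potentials $Q$ with a simply connected analytic droplet. In a suitable conformal coordinate the correction has two parts. One is a universal function times the geodesic curvature of the edge. The other is a displacement of the edge, proportional to $4/\beta-1$ and to the Neumann jump of $\log\Delta Q$. The same expansion holds weakly for all correlation functions. The main step shows that edge statistics decouple from the bulk up to superpolynomially small errors.
\end{abstract}

\maketitle

\section{Introduction and main result}

We work in the setting of \cite{A1}, except that the temperature is now a parameter. For background we refer to \cite{AHM,ST,ZW}.

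\subsection{Planar Coulomb gas ensembles}
Put $dA=d^2z/\pi$ and $\Delta=\d\db$. The Coulomb gas with potential $Q$ at inverse temperature $\beta$ is the probability measure on $\C^n$ proportional to
\[
\prod_{i<j}|z_i-z_j|^\beta\prod_{j}e^{-\beta nQ(z_j)/2}\,dA(z_j).
\]
We assume that $Q$ is lower semicontinuous and that $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$. Let $\sigma$ be the equilibrium measure and $S$ its support, the droplet. Put $\check Q(z)=\int\log|z-w|^2\,d\sigma(w)$, and add a constant to $Q$ so that $Q=\check Q$ on $S$. Throughout we assume:
\begin{itemize}
\item $S$ is a closed Jordan domain with regular real-analytic boundary, and $Q>\check Q$ outside $S$;
\item near $S$, $Q$ is $C^\infty$ and $\Delta Q>0$; near $\d S$ it is real-analytic.
\end{itemize}
Then $d\sigma=\Delta Q\,\mathbf 1_S\,dA$. Let $\nu$ be the outward unit normal, $\dn$ the outward normal derivative and $\kappa$ the curvature of $\d S$. We write $L=\log\Delta Q$. The Poisson modification $f^S$ equals $f$ on $S$ and is its bounded harmonic extension outside. Its normal derivative is taken from the exterior.

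\subsection{Intensity functions}
Let $R_n$ be the density of particles with respect to $dA$. To describe higher correlations near $z_0\in\d S$, let $F$ be the conformal map near $z_0$ such that $F(z_0)=0$, the boundary goes into $i\mathbb R$, the exterior goes to the right, and $|F'|=\sqrt{\Delta Q}$ along $\d S$. Put
\[
\xi=X+iY=\sqrt n\,F(z).
\]
A \emph{local observable} is a sum over distinct indices
\begin{equation}\label{loc}
A=\sum u\big(\xi(z_{j_1}),\dots,\xi(z_{j_k})\big),\qquad u\in C_c^\infty(\C^k,\mathbb R).
\end{equation}
Replacing $u$ by $\sum_i\d u/\d X_i$ gives the observable $\d_XA$, and $\d_YA$ is defined in the same way.

\subsection{Main result}

\begin{thm}\label{main}
Let $0<\beta<2$. There are smooth functions $\rho_\beta,C_\beta$ on $\mathbb R$, depending only on $\beta$, such that for every $Q$ as above
\[
R_n\Big(z_0+\frac{t\,\nu(z_0)}{\sqrt{2n\Delta Q(z_0)}}\Big)=n\Delta Q(z_0)\,\rho_\beta(t)+\sqrt{n\Delta Q(z_0)}\;C(z_0;t)+o(\sqrt n),
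\]
uniformly for $z_0\in\d S$ and bounded $t$. Here, with all quantities evaluated at $z_0$,
\[
C(z_0;t)=\Big(\kappa+\frac{\dn L}2\Big)C_\beta(t)+\frac{\dn L}{\sqrt2}\Big(t\rho_\beta(t)+\frac{t^2}4\rho_\beta'(t)\Big)+\Big(\frac4\beta-1\Big)\frac{\dn(L-L^S)}{4\sqrt2}\,\rho_\beta'(t).
\]
\end{thm}

At $\beta=2$, inserting $\rho_2=\frac12\operatorname{erfc}$ and $C_2(t)=(t^2-2)e^{-t^2}/(6\sqrt{2\pi})$ turns this expression into the formula of \cite[Theorem 1.1]{A1}.

\begin{cor}
If $\Delta Q$ is constant near $S$, then $C(z_0;t)=\kappa(z_0)C_\beta(t)$.
\end{cor}

Thus $\rho_\beta$ and $C_\beta$ are the first two coefficients for $Q=|z|^2$, and they determine the expansion for all other potentials. Theorem \ref{main} follows from a statement about all correlation functions. Put
\[
\kappa_g=\frac{\kappa+\frac12\dn L}{\sqrt{\Delta Q}},\qquad J=\frac{\dn(L^S-L)}{\sqrt{\Delta Q}},\qquad b=\frac4\beta-1 .
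\]
The first quantity is the geodesic curvature of $\d S$ in the metric $\Delta Q\,|dz|^2$.

\begin{thm}\label{all}
Let $0<\beta<2$. There are linear functionals $\bE,\bC$ of the test function $u$, depending only on $\beta$, such that for every local observable
\[
\E A=\bE(A)+\frac1{\sqrt n}\Big(\kappa_g(z_0)\,\bC(A)+\frac b8\,J(z_0)\,\bE(\d_XA)\Big)+o(n^{-1/2}).
\]
\end{thm}

At $\beta=2$ the leading term is due to Hedenmalm and Wennman \cite{HW}. The correction was found by Lee and Riser \cite{LR} for the elliptic Ginibre ensemble, and by Ameur \cite{A1}, building on Charlier \cite{C}, in general. Those proofs use orthogonal polynomials. For $\beta\ne2$ the edge has been studied by formal expansion \cite{ZW}, to first order in $\beta-2$ \cite{CFTW}, and numerically \cite{CSA}. We know of no earlier proof of a formula for the $\sqrt n$-term with a general potential at any $\beta\ne2$.

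As in \cite{A1}, one coefficient is identified through the expectation of fluctuations. We use the following result of Lebl\'e and Serfaty \cite[Theorem 1 and the remark on the first marginal]{LS}.

\begin{thm}\label{LS}
Let $\beta>0$, let $Q$ be as above and smooth on $\C$, and let $f\in C_c^4(\C)$. Then
\[
\E\sum_jf(z_j)-n\int f\,d\sigma\longrightarrow\frac b{8\pi}\int(\mathbf 1_S+L^S)\,\nabla^2f\,d^2z .
\]
\end{thm}

Our strategy is as follows. Observables that are holomorphic in the particles near and outside the edge turn out to be almost uncorrelated with the edge (Section \ref{sdec}). With Ward's identity (Section \ref{slin}), this shows that edge statistics do not change when the bulk is replaced or the exterior is mapped conformally (Section \ref{sinv}). Conformal welding then reduces a general potential to a small perturbation of a radial one, multiplied by a smooth two-body factor. The perturbation gives the curvature term (Section \ref{srad}), and the two-body factor gives the displacement (Section \ref{sproof}).

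\begin{rem}
For $\beta\le2$, dividing the Gibbs weight by the squared Vandermonde determinant leaves a plurisubharmonic weight. This positivity underlies Berman's deviation inequalities \cite{Be}. Boursier and Lebl\'e \cite{BL} combine it with H\"ormander's estimate in their proof of a fluid phase; see also Chafa\"\i\ \cite{Ch} for $\beta=2$. Lemma \ref{locality} is a weighted form of that estimate, in the manner of Combes and Thomas \cite{CT}. Lemma \ref{ES} is a continuous version of a result in \cite{ALOV}. Parts (a) and (b) of Lemma \ref{apr} follow ideas of \cite{A2,T}. The normal velocity in Proposition \ref{resp} is the displacement operator of \cite{AS}.
\end{rem}

\begin{rem}
We do not obtain closed forms for $\rho_\beta$ and $C_\beta$, and our error term is weaker than that of \cite{A1}. The method does not apply for $\beta>2$.
\end{rem}

\section{A priori estimates}

Put $m=\beta/2\in(0,1)$, so that $b=(2-m)/m$. We write $\tr f=\sum f(z_j)$ and $\tilde H=H-\E H$. Norms of random variables refer to the Gibbs measure.

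Fix a small $\varepsilon>0$ and put $\delta=n^{-1/2+\varepsilon}$. We write $a\prec a'$, or $a=O_\prec(a')$, if $|a|\le Cn^{C_0\varepsilon}a'$ with $C_0$ an absolute constant. For a random variable this refers to every $L^p$-norm, $p<\infty$. We take $\varepsilon$ so small that $C_0\varepsilon<1/8$ in all instances. A quantity is \emph{negligible} if it is $O(n^{-N})$ for all $N$.

The \emph{layer} is the set $\{\dist(z,\d S)\le\delta\}$. Let $\chi$ be a smooth function of $\dist(z,\d S)/\delta$ that equals $1$ on the layer and vanishes beyond distance $2\delta$.

A smooth potential, possibly depending on $n$, is \emph{regular} if its droplet ranges over a compact family of analytic Jordan domains and
\[
c\le\Delta Q\le C,\qquad|\nabla Q|\le C(1+|z|),\qquad Q-\check Q\ge c\dist(\cdot,S)^2 .
\]
It is \emph{tame} if moreover $Q$ ranges over a compact family, both in $C^\infty_{\rm loc}$ and among real-analytic functions near $\d S$. For tame $Q$, let $\zeta$ be the function $Q-\check Q$ outside $S$, continued analytically across $\d S$.

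Conversely, suppose we are given $S$, a real-analytic germ $\zeta$ with $\zeta=|\nabla\zeta|=0<\Delta\zeta$ on $\d S$, and a smooth positive probability density $\sigma$ on $S$ equal to $\Delta\zeta$ near $\d S$. Let $\phi$ map the exterior of $S$ conformally onto that of $\D$, fixing $\infty$. Extend $\zeta$ outwards by a regularized maximum with $C(|\phi|^2-1-c)$. Then
\begin{equation}\label{build}
Q=\int\log|\cdot-w|^2\,d\sigma(w)+\zeta\,\mathbf 1_{\C\setminus S}
\end{equation}
is tame, with equilibrium measure $\sigma$.

Let $\omega_j$ be the conditional density of $z_j$ given the other particles.

\begin{lem}\label{apr}
Let $Q$ be regular.
\begin{itemize}
\item[(a)] $\omega_j\le Cne^{-mn(Q-\check Q)}$.
\item[(b)] Up to negligible probability, each disc of radius $n^{-1/2}$ contains at most $\log^2n$ particles.
\item[(c)] Let $\log^2n\le\lambda\le\sqrt n$, and let $d(z)$ be the distance from $z$ to the configuration. Outside an event of probability $O(ne^{-\lambda})$, we have $\int_S\omega_1^{-1}dA\le e^{C\lambda}$, and for a random constant $M$ the field $D(z)=\sum\log|z-z_j|^2-n\check Q(z)-M$ satisfies
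\[
-C\lambda+2\log d(z)\le D(z)\le0\qquad\text{on any fixed compact set.}
\]
\end{itemize}
\end{lem}

\begin{proof}
(a) We have $\Delta\log\omega_j\ge-Cn$ near $S$. The sub-mean inequality on discs of radius $n^{-1/2}$ gives $\omega_j\le Cn$ on $S$. Outside $S$, apply the maximum principle to $\log\omega_j+mn(Q-\check Q)$.

(b) Suppose $z_1,\dots,z_k\in D(a,n^{-1/2})$, and replace them by $a+s(z_i-a)$, $s\in\C$. The Gibbs density times $|s|^{-mk(k-1)}e^{Ck|s|^2}$ is subharmonic in $s$. Compare $s=1$ with the circle $|s|=2$ and integrate. The event has probability at most $2^{-mk(k-1)}e^{Ck}$, and a union bound finishes the proof.

(c) Put $h(z)=\prod|z-z_j|\,e^{-n\check Q(z)/2}$, $h_*=\sup h=\sup_Sh$, and $h_j=\lim_{z\to z_j}h(z)/|z-z_j|$. Then
\[
\omega_j(z)=c_j\big(h(z)/|z-z_j|\big)^{2m}e^{-mn(Q-\check Q)(z)} .
\]
Outside an event of the stated probability, all particles lie in a fixed disc and $\omega_j(z_j)\ge e^{-\lambda}$ for all $j$. Together with (a), this gives $h_*\le e^{C\lambda}h_j$.

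By the Ohsawa--Takegoshi theorem \cite{OT}, for each $a$ there is an entire $q$ with $q(a)=1$ and
\[
\int|q|^2e^{-(n-1)\check Q}(1+|z-a|^2)^{-2}dA\le Ce^{-(n-1)\check Q(a)} .
\]
So $q$ is a polynomial of degree less than $n$, and $|q|e^{-n\check Q/2}\le n^Ce^{-n\check Q(a)/2}$ on compact sets. Lagrange interpolation at the particles gives
\[
1\le n^C\sum_j\frac{h(a)}{|a-z_j|\,h_j}\le e^{C\lambda}\frac{h(a)}{h_*\,d(a)} .
\]
This is the bound for $D$, with $M=2\log h_*$. Finally $h_1\le C\sqrt n\,h_*$ by the sub-mean inequality, and $c_1h_1^{2m}\ge e^{-\lambda}$. Hence $\omega_1\ge e^{-C\lambda}d^{2m}$ on $S$. Since $m<1$, we have $\int_Sd^{-2m}dA\le Cn$.
\end{proof}

The proof of (a) uses smoothness only near $S$. So replacing the potential of Theorem \ref{main} by \eqref{build} changes $\E A$, and $R_n$ near $S$, by $O(e^{-cn})$. We may thus assume that $Q$ is tame. By (a), the probability that some particle lies outside both $S$ and the layer is negligible. We discard such particles without comment.

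By (b), local observables are $\prec1$. By (c), up to negligible probability, the mean of $|D|$ over each disc of radius $n^{-1/2}$ in a fixed compact set is $O(\log^2n)$. For compactly supported $f$ we have $\tr f-n\int f\,d\sigma=\int D\,\Delta f\,dA$. Hence
\begin{equation}\label{rigid}
\tr f-n\int f\,d\sigma\prec1
\end{equation}
whenever $\Delta f$ is $O(1/\delta)$ on the support of $\chi$ and $O(1)$ elsewhere.

\begin{lem}\label{ES}
Every symmetric $H\in L^2$ satisfies $\Var H\le n\,\E\Var(H\,|\,z_2,\dots,z_n)$.
\end{lem}

\begin{proof}
Take $H$ real. Let $D_jH=H-\E(H\,|\,z_i,\ i\ne j)$. Condition on $z_3,\dots,z_n$ and centre $H$. The pair $(z_1,z_2)$ then has a law of the form $|z-w|^{2m}d\mu(z)\,d\mu(w)$.

Put $f(z_1)=\E(H|z_1)$ and $B(f,g)=\E f(z_1)g(z_2)$, so that $B(f,1)=0$. The kernel $|z-w|^{2m}$ is of negative type because $m\le1$. Thus $B(f-c,f-c)\le0$ when $\int(f-c)\,d\mu=0$, and so $B(f,f)\le0$. Therefore
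\[
\langle D_1H,D_2H\rangle=\|H-f(z_1)-f(z_2)\|^2-B(f,f)\ge0 .
\]
It follows that $\mathcal L=\sum D_j$ satisfies $\mathcal L^2\ge\mathcal L$ on symmetric functions. Its kernel consists of the constants, so its spectral gap is at least $1$.
\end{proof}

Let $y$ be supported where $\chi$ is, with $|y|\le a$. That set contains $O_\prec(\sqrt n)$ particles. Apply the lemma to the powers $(\widetilde{\tr y})^k$, comparing with the value obtained by deleting one particle. Induction gives
\begin{equation}\label{layer}
\widetilde{\tr y}\prec a\,n^{1/4}.
\end{equation}

\section{Decoupling of the edge from the bulk}\label{sdec}

In this section $Q$ is regular. For open $U$, let $\cH(U)$ be the space of symmetric $H\in L^2$ that are holomorphic in $z_j$ on $\{z_j\in U\}$. Let $P_U$ be the orthogonal projection onto it.

Let $\mathcal V$ be the Vandermonde determinant. Since $m\le1$, the function $\mathcal VH$ is locally square integrable. It is also antisymmetric, so no poles on the diagonals can occur and $\cH(U)$ is closed.

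\begin{lem}\label{locality}
Let $K$ be compact, let $B\in\cH(\C\setminus K)$, and let $U$ contain the $d$-neighbourhood of $K$, where $d\ge n^{-1/2}$. There is an entire symmetric $G\in L^2$ with
\[
\|P_UB-G\|\le Ce^{-cd\sqrt n}\|B\|,\qquad\|B-G\|^2\le\frac Cn\sum_j\|\db_jB\|^2 .
\]
\end{lem}

\begin{proof}
Up to normalization, $\|B\|$ is the norm of $f=\mathcal VB$ in $L^2(e^{-\Phi})$, where
\[
\Phi=mn\sum Q(z_j)+(1-m)\sum_{i<j}\log|z_i-z_j|^2 .
\]
Fix $N\ge ne^{2d\sqrt n}$. For $0<\eta<1/2$, replace $\log|z|^2$ by $\psi(z)=N^{-1}\sum_{k=1}^N\log(|z|^2+\eta^k)$. Then $0\le|z|^2\Delta\psi\le C/N$.

For the regularized weight and $(0,1)$-forms $\alpha$, put $\q(\alpha,\alpha)=\|\db\alpha\|^2+\|\db^*\alpha\|^2$. Test forms are dense in the domain of $\q$, and by \cite[Chapter IV]{Ho}
\[
\q(\alpha,\alpha)=\sum_{j,k}\|\db_k\alpha_j\|^2+\int\Big(mn\sum_j\Delta Q(z_j)|\alpha_j|^2+(1-m)\sum_{i<j}\Delta\psi(z_i-z_j)|\alpha_i-\alpha_j|^2\Big)e^{-\Phi}.
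\]
In particular $\q(\alpha,\alpha)\ge cn\|\alpha\|^2$.

Let $\alpha$ solve $\q(\alpha,\alpha')=\langle f,\db^*\alpha'\rangle$ for all $\alpha'$. Testing with $\alpha'\perp\ker\db$ shows that $\db\alpha=0$. So $f_\eta=f-\db^*\alpha$ is the projection of $f$ onto the entire functions. Moreover $\q(\alpha,\alpha)\le\|f\|^2$ and $\|f-f_\eta\|^2\le Cn^{-1}\|\db f\|^2$.

For a bounded real Lipschitz function $g$ on $\C$, define $(g\alpha)_j=g(z_j)\alpha_j$. The formula for $\q$ gives
\begin{gather}
\q(g\alpha,g\alpha)\le\re\q(\alpha,g^2\alpha)+\sum_j\|\alpha_j\,\db g(z_j)\|^2+\frac{Cn}N\Lip(g)^2\|\alpha\|^2,\label{ims}\\
\q(g\alpha,g\alpha)\le C\big(\sup g^2+n^{-1}\Lip(g)^2\big)\,\q(\alpha,\alpha).\label{mult}
\end{gather}
Both hold for every form in the domain. Take $\tau=\exp\big(s\min\{(\dist(\cdot,K)-d/4)_+,d\}\big)$ with $s=c\sqrt n$ and $c$ small. Since $\tau=1$ near $K$ and $\db_jf=0$ for $z_j\notin K$,
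\[
\q(\alpha,\tau^2\alpha)=\langle f,\db^*(\tau^2\alpha)\rangle=\langle f,\db^*\alpha\rangle\le\|f\|^2 .
\]
For $g=\tau$, the last two terms of \eqref{ims} are at most $Cs^2\|\tau\alpha\|^2$ and can be absorbed. Hence $\q(\tau\alpha,\tau\alpha)\le C\|f\|^2$.

Let $\theta$ be a cutoff equal to $1$ within distance $d/2$ of $K$ and to $0$ beyond distance $3d/4$. Applying \eqref{mult} to $\tau\alpha$ with $g=(1-\theta)/\tau$ gives
\[
\|\db^*((1-\theta)\alpha)\|\le Ce^{-sd/4}\|f\| .
\]
On the other hand, $\db^*(\theta\alpha)$ is orthogonal to $\mathcal V\cH(U)$. So for $H\in\cH(U)$,
\[
|\langle f-f_\eta,\mathcal VH\rangle|\le Ce^{-sd/4}\|f\|\,\|\mathcal VH\| .
\]
As $\eta\downarrow0$ the weights increase to the original one. Along a subsequence, $f_\eta$ converges to an antisymmetric entire function $\mathcal VG$, and both estimates pass to the limit.
\end{proof}

From now on let $K=\{z\in S:\dist(z,\d S)\ge\delta/2\}$. Let $\cO$ be the class of symmetric $B\in L^2$ that are holomorphic in each variable on $\hat\C\setminus K$, \emph{including at infinity}. It contains every function of the particles in $K$.

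\begin{prop}\label{dec}
If $B\in\cO$ and $A$ is a local observable, then
\[
|\Cov(A,B)|\le Ce^{-cn^\varepsilon}\|B\|_2 .
\]
If also $\|B\|_3\le n^C$, then $\Var B\le Cn^{-1}\sum_j\|\db_jB\|^2$ up to a negligible term.
\end{prop}

\begin{proof}
Let $U=\{z\in S:\dist(z,\d S)>\delta/4\}$, and normalize $\|B\|_2=1$. Put $G'=P_UB$. Lemma \ref{locality} gives an entire $G$ with $\|G-G'\|\le Ce^{-c_1n^\varepsilon}$. We show by a Liouville argument that $G$ is almost constant.

\emph{Step 1: $G'$ is holomorphic in each variable on $\hat\C\setminus\bar U$.} Condition on the particles outside $U$, and fix $a\in U$. The particles in $U$ then have weight $|\Gamma|^2w$, where $w$ does not involve the outer positions and
\[
\Gamma=\prod_{z_k\in U}\ \prod_{z_j\notin U}\Big(\frac{z_k-z_j}{a-z_j}\Big)^m .
\]
As $U$ is a Jordan domain, $\Gamma$ has a zero-free branch that is holomorphic in $z_k\in U$ and in $z_j\in\hat\C\setminus\bar U$. Let $\Pi$ be the projection onto holomorphic functions in $L^2(w)$. Then $G'=\Gamma^{-1}\Pi(\Gamma B)$, which is holomorphic in the outer variables.

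\emph{Step 2: $G$ hardly depends on $z_1$.} Fix $z_2,\dots,z_n$, and let $c_*$ be the value of $G'$ at $z_1=\infty$. Take a cutoff $\theta$ supported in $S$ and equal to $1$ near $\bar U$. Cauchy's formula for $\theta G+(1-\theta)G'$ on the sphere gives
\[
|G(z)-c_*|\le|G-G'|(z)+\sqrt n\int_S\frac{|G-G'|(w)}{|z-w|}\,dA(w).
\]
Integrate against $\omega_1\le Cn$ and use the Cauchy--Schwarz inequality:
\[
\int|G-c_*|\,\omega_1\le n^C\Big(1+\int_S\omega_1^{-1}\Big)^{1/2}\Big(\int|G-G'|^2\omega_1\Big)^{1/2}.
\]
Apply Lemma \ref{apr}(c) with $\lambda=c_2n^\varepsilon$ and $c_2$ small. Outside an event of probability $O(ne^{-\lambda})$, the integral of $|G-c_*|$ is $O(e^{-\lambda})$.

\emph{Step 3: $G$ is almost constant.} Let $G_T$ be the nearest point to $G$ in the disc of radius $T=e^{\lambda/10}$. By Step 2 and Lemma \ref{ES}, $\Var G_T\le Ce^{-\lambda/2}$. Also $\|G-G_T\|_{3/2}\le CT^{-1/3}$. Since $\E G'=\E B$,
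\[
\|G-\E B\|_{3/2}+\|G'-\E B\|_{3/2}\le Ce^{-cn^\varepsilon}.
\]
Now $A$ is real and belongs to $\cH(U)$, so $\Cov(A,B)=\E[A(G'-\E B)]$. This proves the first claim. For the second, write $\Var B=\langle\tilde B,B-G\rangle+\langle\tilde B,G-\E B\rangle$ and use Lemma \ref{locality}.
\end{proof}

We call a random variable \emph{null} if it has the form $B_1+\bar B_2$ with $B_1,B_2\in\cO$ polynomially bounded in $L^2$. Its covariance with any local observable is negligible.

\section{Linear response}\label{slin}

In this section $Q$ is tame. For a smooth function $v$ of polynomial growth, put
\[
W_v=m\sum_{i<j}\frac{v(z_i)-v(z_j)}{z_i-z_j}+\tr(\d v-mn\,v\,\d Q).
\]
Write $v\cdot\nabla=\sum_j(v(z_j)\d_j+\overline{v(z_j)}\,\db_j)$. Integration by parts gives Ward's identity, cf.\ \cite{AHM}:
\begin{equation}\label{ward}
\E[HW_v]=-\E\sum_jv(z_j)\,\d_jH,\qquad\text{and so}\qquad\E[H\cdot2\re W_v]=-\E[v\cdot\nabla H].
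\end{equation}

\begin{lem}\label{aniso}
Let $f$ be smooth and put $v=\db f/\Delta Q$. Suppose that outside $K$ we have $f=h+v\,\d\zeta$, with $h$ and $v$ holomorphic, $h$ bounded and $v=O(z)$. Suppose also that $\|v\|_{C^1(S)}\le C$ and $\|v\|_{C^2(S)}\le C/\delta$. Then
\[
B=\tr f+W_v/(mn)
\]
belongs to $\cO$, and $\Var B\le C/n$.
\end{lem}

\begin{proof}
Outside $K$, the function $\d(Q-\zeta)$ is holomorphic and $O(1/z)$. So $f-v\,\d Q$, $\d v$ and $(v(z)-v(w))/(z-w)$ are all holomorphic in $z\in\hat\C\setminus K$. Thus $B\in\cO$.

Let $\mathcal F_j=m\sum_{k\ne j}(z_j-z_k)^{-1}-mn\,\d Q(z_j)$, the $\d_j$-derivative of the logarithm of the Gibbs density. Direct computation gives
\[
mn\,\db_jB=\db v(z_j)\,\mathcal F_j+\Delta v(z_j).
\]
Integration by parts gives $\E|\mathcal F_j|^2=mn\,\E\Delta Q(z_j)\le Cn$. Hence $\sum_j\|\db_jB\|^2\le C$, and Proposition \ref{dec} applies.
\end{proof}

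Below, test functions are smooth near $S$ and real-analytic near $\d S$. The estimates are multilinear in their $C^4$-norms near $S$ and their analytic norms near $\d S$.

\begin{prop}\label{resp}
To each real test function $f$ there corresponds a field $v$, which is holomorphic and independent of $n$ in the layer, with
\[
\re(v\bar\nu)=\frac{\dn(f-f^S)}{4\Delta Q}\qquad\text{on }\d S,
\]
such that the following hold for local observables $A$ and test functions $g,g'$.
\begin{itemize}
\item[(i)] $\Cov(A,\tr f)=(mn)^{-1}\E[v\cdot\nabla A]+O_\prec(n^{-3/4})$. In particular this is $\prec n^{-1/2}$.
\item[(ii)] $\E[\tilde A\,\widetilde{\tr f}\,\widetilde{\tr g}]\prec n^{-3/4}$ and $\E[\widetilde{\tr f}\,\widetilde{\tr g}\,\widetilde{\tr g'}]\prec n^{-1/2}$.
\item[(iii)] If $f$ is harmonic in $S$, then
\[
\Cov(\tr g,\tr f)=\frac1{m\pi}\oint_{\d S}g\,\re(v\bar\nu)\,\Delta Q\,ds+O_\prec(n^{-1/2}).
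\]
\end{itemize}
\end{prop}

\begin{proof}
Solve two exterior Dirichlet problems to obtain holomorphic functions $h$ and $v$ with $f^S=2\re h$ outside $S$ and with $\re(v\bar\nu)$ as stated. For the second, write $v=k\phi/\phi'$ with $k$ bounded, so that the condition prescribes $\re k$. Both functions extend across $\d S$.

The remainder $f-2\re(h+v\,\d\zeta)$ vanishes to second order on $\d S$. Let $r$ be $\chi$ times this remainder. Let $\theta$ be a fixed cutoff equal to $1$ outside $S$ and near $\d S$, and put
\[
f_+=\theta(h+v\,\d\zeta)+\tfrac12\mathbf 1_S(1-\chi)\big(f-2\theta\re(h+v\,\d\zeta)\big).
\]
Then $2\re f_+=f-r$ on $S$ and in the layer. Redefine $v$ inside $S$ as $\db f_+/\Delta Q$; this does not change it in the layer. Lemma \ref{aniso} applies to $f_+$, and \eqref{layer} applies to $r\prec1/n$. We obtain
\begin{equation}\label{split}
\widetilde{\tr f}=-\frac2{mn}\re W_v+2\re B+Z,\qquad B\in\cO,\quad\|B\|_2\le Cn^{-1/2},\quad Z\prec n^{-3/4}.
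\end{equation}
Part (i) follows from \eqref{ward} and Proposition \ref{dec}.

For (iii), use \eqref{split}, \eqref{ward} and \eqref{rigid}. The covariance equals $m^{-1}\int v\cdot\nabla g\,d\sigma+O_\prec(n^{-1/2})$. Now integrate by parts, noting that $\operatorname{div}(v\Delta Q)=\Delta(f-r)=-\Delta r$ has $L^1$-norm $O(\delta)$. The second bound in (ii) follows from the same three formulas.

For the first bound in (ii), insert \eqref{split}. The term $Z$ contributes $O_\prec(n^{-3/4})$. The term $W_v$ contributes
\[
(mn)^{-1}\,\E\big[\widetilde{\tr g}\;v\cdot\nabla A+\tilde A\,\tr(v\cdot\nabla g)\big].
\]
This is $\prec1/n$, by \eqref{rigid} and by (i) for the local observable $n^{-1/2}v\cdot\nabla A$.

It remains to bound $\E[\tilde A\,B\,\widetilde{\tr g}]$. Insert \eqref{split} for $g$, with field $v_1$. Up to $O_\prec(1/n)$ we are left with
\[
(mn)^{-1}\,\E\big[B\,v_1\cdot\nabla A+\tilde A\,v_1\cdot\nabla B\big].
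\]
The first term is $\prec1/n$. The second is negligible, because $v_1\cdot\nabla B$ belongs to $\cO$ and is polynomially bounded. Indeed, $v_1\cdot\nabla$ turns the pair kernel of $B$ into
\[
\frac{(v_1\cdot\nabla v)(z)-(v_1\cdot\nabla v)(w)}{z-w}-\frac{(v(z)-v(w))(v_1(z)-v_1(w))}{(z-w)^2},
\]
which is holomorphic for $z\in\hat\C\setminus K$. The one-body terms are likewise holomorphic there.
\end{proof}

\section{Invariance of the edge statistics}\label{sinv}

\begin{prop}\label{inv}
Let $A$ be a local observable at a point of $\T$. In each of the following cases the two expectations differ by a negligible amount.
\begin{itemize}
\item[(a)] Those of $A$ for two regular potentials with droplet $\bar\D$ and the same Laplacian in the layer.
\item[(b)] Those of $A$ for $n$ particles in a regular potential $Q$ with droplet $\bar\D$, and for $n+1$ particles in a suitable regular potential $Q'$ with droplet $\bar\D$ and $(n+1)\Delta Q'=n\Delta Q$ near $\T$.
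\item[(c)] That of $A(\phi(z_1),\dots,\phi(z_n))$ for a tame $Q$ with exterior map $\phi$, and that of $A$ for a tame $Q'$ with droplet $\bar\D$ and germ $\zeta'=\zeta\circ\phi^{-1}$.
\end{itemize}
\end{prop}

\begin{proof}
(a) The difference $Q'-Q$ is harmonic in the layer. In the outer half of the layer it agrees with the bounded harmonic function $\check Q'-\check Q$, since the Cauchy data on $\T$ agree. So $Q'-Q=2\re h$ in the layer outside $K$, with $h$ holomorphic on $\hat\C\setminus K$. Thus $\tr(Q'-Q)$ is null. Along the segment from $Q$ to $Q'$, the derivative of $\E A$ is $-mn\Cov(A,\tr(Q'-Q))$, which is negligible.

(b) Let $q\ge\log|z|^2$ be smooth, radial and subharmonic, with equality for $|z|\ge n^{-1/2}$ and $\Delta q\le Cn$. Put $(n+1)Q'=nQ+q$. Given that $z_{n+1}=0$, the other particles follow the $n$-particle law weighted by
\[
H=\prod_j|z_j|^{2m}e^{-mq(z_j)} .
\]
This is a function of the particles in $K$. By Lemma \ref{apr}, $0\le H\le1$ and $\E H\ge e^{-C\log^3n}$. By Proposition \ref{dec}, $\E'(A\,|\,z_{n+1}=0)-\E A$ is negligible.

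Next let $B$ count the particles in $D(0,\eta)$, where $\eta=n^{-N}$. Lemma \ref{apr}(c) gives $\E'B\ge e^{-C\log^2n}$. So $\E'A$ is negligibly close to $\E'[AB]/\E'B$, which is an average of $\E'(A\,|\,z_{n+1}=a)$ over $|a|<\eta$.

The conditional laws for $a$ and for $0$ are within $n^C\sqrt\eta$ in total variation. Indeed, $\prod|1-a/z_j|^{2m}=1+O(n\sqrt\eta)$ unless some $|z_j|<\sqrt\eta$, and Lemma \ref{apr}(a) bounds the probability of that event. Since $N$ is arbitrary, (b) follows.

(c) Put $\psi=\phi^{-1}$ and $\psi_t(w)=t\psi(w/t)$ for $0\le t\le1$; the map $\psi_0$ is linear. Let $\phi_t=\psi_t^{-1}$. Use \eqref{build} to construct a smooth tame family $Q_t$ with exterior maps $\phi_t$, with $\zeta_t=\zeta'\circ\phi_t$, and with $Q_1=Q$ near $S$.

The field $v=\dot\psi_t\circ\phi_t$ is holomorphic outside a compact subset of the interior of the droplet, and $v=O(z)$. There $\dot\zeta_t=-2\re(v\,\d\zeta_t)$, while $\dot Q_t-\dot\zeta_t$ is bounded and harmonic. Hence $\dot Q_t=2\re f$, where $f$ is as in Lemma \ref{aniso} with a field equal to $-v$ near the edge. By \eqref{ward} and Proposition \ref{dec}, for a fixed local observable $H$,
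\[
\frac d{dt}\E_tH=-mn\Cov_t(H,\tr\dot Q_t)=\E_t[v\cdot\nabla H]+\text{negligible}.
\]
Also $\frac d{dt}(A\circ\phi_t)=-v\cdot\nabla(A\circ\phi_t)$. So $\E_t[A\circ\phi_t]$ is constant up to a negligible error. At $t=0$, rescale and apply (a).
\end{proof}

\section{Existence and structure of the subleading term on the disc}\label{srad}

Here $S=\bar\D$, $z_0=1$, $z=e^{x+i\theta}$ and $\xi=X+iY=\Lambda\log z$, with $\Lambda^2$ comparable to $n$. For $|\gamma|\le C/\Lambda$, let $\E_{\Lambda,\gamma}$ refer to a radial tame potential with
\[
n\zeta=\Theta(X):=2X^2+\gamma X^3\qquad\text{near }\T .
\]
By Proposition \ref{inv}(a,b), $\E_{\Lambda,\gamma}A$ depends on $n$ and on the choice of potential only through negligible terms. We say that $Z$ has \emph{frequency} $k$ if rotating all particles by $\theta$ multiplies $Z$ by $e^{ik\theta}$. Put $U=D(1,\delta)$.

\begin{lem}\label{chiral}
Let $Q$ be radial and regular. Let $Z$ be a sum of symmetric terms whose frequencies are all $\le0$ or all $\ge0$. Suppose $Z=Z'+Z''$, where $Z'$ does not depend on the positions of the particles in $U$. Then
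\[
|\Cov(A,Z)|\le\|A\|\,\|Z''\|+Ce^{-cn^\varepsilon}\|Z\| .
\]
\end{lem}

\begin{proof}
By conjugation we may assume that the frequencies are $\le0$. We may also assume that $\E Z=0$. Then $Z$ is orthogonal to all entire functions. Lemma \ref{locality}, applied to $A$, shows that $P_UA$ is within $Ce^{-cn^\varepsilon}$ of an entire function. Finally $A-P_UA\perp Z'$.
\end{proof}

\begin{lem}\label{pert}
Let $Q^*$ be tame, with droplet $\bar\D$ and $\Delta Q^*=\ell^2$ on $\T$. Put $\Lambda=\ell\sqrt n$ and write $n\zeta^*=2X^2+\gamma(\theta)X^3+O(nx^4)$. Then
\[
\E^*A=\E_{\Lambda,0}A+\gamma(0)\,c_\Lambda(A)+O_\prec(n^{-3/4}),
\]
where $c_\Lambda(A)=-m\Cov_{\Lambda,0}(A,\tr(\chi X^3))\prec1$.
\end{lem}

\begin{proof}
The bound on $c_\Lambda$ follows from Lemma \ref{chiral}. Let $Q_0$ be the potential of $\E_{\Lambda,0}$, and put $y=\chi\,(n\zeta^*-2X^2)\prec n^{-1/2}$. The potentials $Q_0+ty/n$, $0\le t\le1$, are regular with droplet $\bar\D$. By Proposition \ref{inv}(a) we may replace $Q^*$ by $Q_0+y/n$.

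Put $Z=\tr y$. By \eqref{layer}, $\tilde Z\prec n^{-1/4}$ for every $t$. Taylor's formula in $t$ gives
\[
\E^*A=\E A-m\Cov(A,Z)+\tfrac{m^2}2\Cov(A,\tilde Z^2)+O_\prec(n^{-3/4}),
\]
where the right side refers to $\E_{\Lambda,0}$.

Expand $Z=\sum_kZ_k$ into frequencies, and let $\hat\gamma_k$ be the Fourier coefficients of $\gamma$. By analyticity, the following bounds carry a factor $e^{-c|k|}$, and $e^{-c|l|}$ where $l$ occurs. The particles in $U$ contribute $O_\prec(1/n)$ to $Z_k-\hat\gamma_k\tr(\chi X^3)$. They contribute $O_\prec(n^{-1/2})$ to $Z_k$, and hence $O_\prec(n^{-3/4})$ to $\tilde Z_k\tilde Z_l$. Apply Lemma \ref{chiral} to each of these variables and sum.
\end{proof}

\begin{lem}\label{scale}
For fixed $u$ and $\gamma$,
\[
\Lambda\d_\Lambda\E_{\Lambda,\gamma}A=-\frac b{4\Lambda}\,\E_{\Lambda,\gamma}\d_XA+O_\prec(n^{-3/4}).
\]
\end{lem}

\begin{proof}
We vary $\Lambda$ at fixed $n$ through a smooth family of potentials. Put
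\[
T_k=\tr\big(\chi e^{-ik\theta}X\Theta'(X)\big),\qquad\mathcal D=\sum_j(\xi_j\d_{\xi_j}+\bar\xi_j\d_{\bar\xi_j}).
\]
Since $\Lambda\d_\Lambda\tr(nQ)-T_0$ is null,
\begin{equation}\label{dL}
\Lambda\d_\Lambda\E A=\E\,\mathcal DA-m\Cov(A,T_0)+\text{negligible}.
\end{equation}
The combination $T_0-2T_1+T_2$ has non-positive frequencies and contains the factor $(1-e^{-i\theta})^2$, which is $\prec1/n$ in $U$. By Lemma \ref{chiral},
\begin{equation}\label{second}
\Cov(A,T_0)=2\Cov(A,T_1)-\Cov(A,T_2)+O_\prec(1/n).
\end{equation}

We compute the right side by Ward's identity. Let $k\in\{1,2\}$ and $p_k=\tr z^k$. Take $v=z^{1-k}$, cut off near $0$, and $v_1=z^{1+k}$. Near $\T$ we have $z\,\d(nQ)=n+\Lambda\Theta'/2$. So, modulo null terms,
\[
W_v=-\tfrac m2\tr(\chi z^{-k}\Lambda\Theta'),\qquad W_{v_1}=\Phi_k-\tfrac m2\tr(\chi z^k\Lambda\Theta'),
\]
where $\Phi_1=(2-m)p_1$ and $\Phi_2=\frac32(2-m)p_2+\frac m2p_1^2$. Next,
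\[
\Lambda(\bar z^k-z^{-k})=2kXe^{-ik\theta}+O(|X|^3/n).
\]
By \eqref{layer}, $W_v-\overline{W_{v_1}}=mkT_k-\bar\Phi_k$ up to null terms and $O_\prec(n^{-3/4})$.

Rotation invariance gives $\E\,\d_YA=0$. Put $\mathcal S=\sum_j(\xi_j^2\d_{\xi_j}-\bar\xi_j^2\d_{\bar\xi_j})$. Then \eqref{ward} gives
\begin{align*}
\E[A(W_v-\overline{W_{v_1}})]&=-\Lambda\,\E\sum_j\big(e^{-k\xi_j/\Lambda}\d_{\xi_j}-e^{k\bar\xi_j/\Lambda}\d_{\bar\xi_j}\big)A\\
&=k\,\E\,\mathcal DA-\frac{k^2}{2\Lambda}\E\,\mathcal SA+O_\prec(1/n).
\end{align*}
Insert this in \eqref{second}. The terms with $\mathcal S$ cancel, and
\[
m\Cov(A,T_0)=\E\,\mathcal DA+2\Cov(A,\bar\Phi_1)-\tfrac12\Cov(A,\bar\Phi_2)+O_\prec(n^{-3/4}).
\]
For $f=\bar z^k$ we have $\dn(f-f^S)(1)=2k$, and $\Delta Q=\Lambda^2/n$ on $\T$. By Proposition \ref{resp}(i,ii), up to $O_\prec(n^{-3/4})$,
\[
\Cov(A,\bar p_k)=\frac k{2m\Lambda}\E\,\d_XA,\qquad\Cov(A,\bar p_1^2)=0 .
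\]
So the two $\Phi$-terms add up to $(2-m)(2-\frac32)(2m\Lambda)^{-1}\E\,\d_XA=\frac b{4\Lambda}\E\,\d_XA$. Now use \eqref{dL}.
\end{proof}

\begin{prop}\label{disc}
There are functionals $\bE$ and $\mathbf c$, depending only on $\beta$ and invariant under translations in $Y$, such that in the situation of Lemma \ref{pert}
\[
\E^*A=\bE(A)+\frac b{4\Lambda}\bE(\d_XA)+\gamma(0)\,\mathbf c(A)+O_\prec(n^{-3/4}).
\]
\end{prop}

\begin{proof}
Integrate Lemma \ref{scale} over dyadic intervals, changing $n$ between them. This shows that $\E_{\Lambda,0}A$ has a limit $\bE(A)$, with error $\prec1/\Lambda$. Insert this estimate for $\d_XA$ and integrate again:
\[
\E_{\Lambda,0}A=\bE(A)+\frac b{4\Lambda}\bE(\d_XA)+O_\prec(\Lambda^{-3/2}).
\]
Now take $\gamma=1/\Lambda$ and $\Lambda'\in[\Lambda,2\Lambda]$. By Lemma \ref{pert}, $\E_{s,\gamma}\d_XA=\bE(\d_XA)+O_\prec(1/\Lambda)$ for $s\in[\Lambda,\Lambda']$. So by Lemma \ref{scale}, $\E_{s,\gamma}A-\E_{s,0}A$ varies by $O_\prec(\Lambda^{-3/2})$ on this interval. By Lemma \ref{pert} this means that $c_{\Lambda'}(A)-c_\Lambda(A)\prec\Lambda^{-1/2}$. Hence $c_\Lambda(A)=\mathbf c(A)+O_\prec(\Lambda^{-1/2})$. Invariance in $Y$ comes from rotation invariance.
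\end{proof}

\section{Proof of the main result}\label{sproof}

\subsection{Welding}
Let $2\pi\ell=\oint_{\d S}\sqrt{\Delta Q}\,ds$ and $\Lambda=\ell\sqrt n$. Let $\tau$ be the analytic diffeomorphism of $\T$ for which $\tau\circ\phi$ sends $z_0$ to $1$ and $\sqrt{\Delta Q}\,ds$ to $\ell\,d\theta$. Then $\xi=\Lambda\log(\tau\circ\phi)$.

The germ $\zeta^*=\zeta\circ(\tau\circ\phi)^{-1}$ satisfies $\Delta\zeta^*=\ell^2$ on $\T$. Extend it by \eqref{build} to a tame potential $Q^*$ with measure $\sigma^*$, and put $L^*=\log\Delta Q^*$. Geodesic curvature is intrinsic, and $\Delta_\xi(n\zeta^*)=|z|^2\Delta Q^*/\ell^2$. Hence at the point $1$,
\begin{equation}\label{geo}
2+\d_xL^*=2\ell\,\kappa_g(z_0),\qquad\gamma(0)=\frac{4\kappa_g(z_0)}{3\sqrt n}.
\end{equation}

By the welding theorem for analytic diffeomorphisms \cite{LV}, there is an analytic Jordan curve with conformal maps $g$ from $\D$ onto its interior and $\psi_1$ from the exterior of $\D$ onto its exterior, such that $g\circ\tau=\psi_1$ on $\T$. Normalize $\psi_1(\infty)=\infty$, $g(0)=0$ and $g'(0)=1$.

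Put $g_t(w)=g(tw)/t$. Let $Q_t$ be the tame potential with measure $(g_t)_*\sigma^*$ and germ $\zeta^*\circ g_t^{-1}$, so that $Q_0=Q^*$. Let $\E_t$ be the expectation for $Q_t$, expressed in the coordinates $w_j=g_t^{-1}(z_j)$.

The germs of $Q$ and $Q_1$ agree when transported to $\T$ by their exterior maps. By Proposition \ref{inv}(c), $\E A-\E_1A$ is negligible. Moreover, $Q$ and $Q_1$ have the same function $J$. Indeed, the map $\psi_1\circ\phi$ changes $L$ by the logarithm of its squared derivative, which is bounded and harmonic in the exterior and across the edge.

\subsection{The displacement}
Choose $r>1$ so that $g$ is univalent in a neighbourhood of $|w|\le r^3$. We may restrict the particles to $|w|<\sqrt r$. Put
\[
k_t(w,w')=\log\frac{g_t(w)-g_t(w')}{w-w'},\qquad\mu=\sum\delta_{w_j}-n\sigma^* .
\]
By \eqref{build}, $Q_t\circ g_t=Q^*+2\re\int k_t(\cdot,w')\,d\sigma^*(w')$. So the density of $\E_t$ with respect to $\E_0$ is proportional to $e^{\Phi_t}$, where
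\[
\Phi_t=m\re\iint k_t\,d\mu\,d\mu+(2-m)\re\int k_t(w,w)\,d\mu(w).
\]
Put $f_i=\int w^i\,d\mu$ for $i\ge1$. Then $\dot\Phi_t=\re\big(\sum c_{ij}f_if_j+\sum d_if_i\big)$, with $|c_{ij}|\le Cr^{-3i-3j}$ and $|d_i|\le Cr^{-3i}$. Centring the $f_i$ gives
\[
\dot\Phi_t=\tr h_t+\re\sum c_{ij}\tilde f_i\tilde f_j+\text{const}.
\]
Here $h_t$ is real and harmonic, and its norm is $O(1+M(t))$, where $M(t)=\sum r^{-2i}|\E_tf_i|$.

By Theorem \ref{LS} and the uniform boundedness principle, $M(0)\le C$. Proposition \ref{resp}(ii,iii) gives $|\frac d{dt}\E_tf_i|\le Cr^i(1+M(t))$. By Gronwall's inequality, $M(t)$ and $h_t$ are bounded uniformly in $n$ and $t$.

Let $v_t$ be the field that Proposition \ref{resp} associates with $h_t$, written in the coordinate $w$. Put
\[
s_n(\theta)=\frac1m\int_0^1\re\big(v_t(e^{i\theta})e^{-i\theta}\big)\,dt .
\]
The functions $s_n$ are bounded in $C^1$. Proposition \ref{resp}(i,ii) gives
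\[
\frac d{dt}\E_tA=\frac1{mn}\E_t[v_t\cdot\nabla A]+O_\prec(n^{-3/4})\prec n^{-1/2}.
\]
Apply this bound to $\d_XA$ and $\d_YA$, and use Proposition \ref{disc}. Up to $O_\prec(n^{-1/2})$ we get $\E_t\d_XA=\bE(\d_XA)$ and $\E_t\d_YA=0$. Therefore
\begin{equation}\label{shift}
\E_1A-\E_0A=\frac\Lambda n\,s_n(0)\,\bE(\d_XA)+O_\prec(n^{-3/4}).
\end{equation}
In the same way, Proposition \ref{resp}(ii,iii) gives, for each harmonic polynomial $f$,
\begin{equation}\label{ident}
(\E_1-\E_0)\int f\,d\mu=\frac{\ell^2}\pi\int_0^{2\pi}f(e^{i\theta})\,s_n(\theta)\,d\theta+o(1).
\end{equation}

We now identify the limit of $s_n$. For $f$ harmonic near a droplet $S$, Green's formula turns the limit in Theorem \ref{LS} into
\[
\frac b{8\pi}\oint_{\d S}(f\,\dn L^S-L\,\dn f)\,ds .
\]
This vanishes for $Q^*$, since $L^*$ is constant on $\T$.

For $Q_1$, write $L_1=\log\Delta Q_1$. The function $L^\flat=L_1-L^*\circ g^{-1}$ is harmonic near the droplet, and differs from $L_1$ by a constant on its boundary. So the limit is $\frac b{8\pi}\oint f\,\dn(L_1^S-L^\flat)\,ds$. By \eqref{ident}, all Fourier coefficients of $s_n$ converge, and hence $s_n$ converges uniformly. Using \eqref{geo},
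\[
\ell^2s_n(0)\longrightarrow\frac b8\,\d_x\big[(L_1^S-L_1)\circ g+L^*\big](1)=\frac b8\,(\ell J+2\ell\kappa_g-2).
\]
Combine this with \eqref{shift}, \eqref{geo} and Proposition \ref{disc}. The last term cancels $b/(4\Lambda)$. With $\bC(A)=\frac43\mathbf c(A)+\frac b4\bE(\d_XA)$ we obtain
\begin{equation}\label{final}
\E A=\bE(A)+\frac1{\sqrt n}\Big(\kappa_g\,\bC(A)+\Big(\frac b8J+\eta_n\Big)\bE(\d_XA)\Big)+O(n^{-5/8}),
\end{equation}
where $\eta_n\to0$ is a number independent of $A$. Changing $z_0$ only rotates the coordinate $w$, so everything is uniform in $z_0$. This proves Theorem \ref{all}.

The error in \eqref{final} depends on $u$ only through its support and a fixed $C^j$-norm. For $Q=|z|^2$ the welding is trivial and $\eta_n=0$.

\subsection{The 1-point function}
Let $\varrho_n(\xi)=R_n(z)/(n|F'(z)|^2)$. We first show that each derivative of $\varrho_n$ is $\prec1$ on compact sets.

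Let $\mathbb B$ be a disc about $z_0$ with radius of order $n^{-1/2}$. Let $v$ be a field of size $n^{-1/2}$, constant on $\mathbb B$ and supported in $2\mathbb B$. Iterating \eqref{ward} gives
\[
\E[(v\cdot\nabla)^k\tr u]=\E[P_k\tr u],
\]
where $P_k$ is a polynomial in the variables $(v\cdot\nabla)^i\re W_v$.

In these variables, each particle and each pair of particles in $3\mathbb B$ contributes a bounded term. The remaining terms are derivatives, at scale $n^{-1/2}$ and at points of $2\mathbb B$, of
\[
\Psi=\sum_{z_l\notin3\mathbb B}\log|\cdot-z_l|^2-nQ .
\]
By Lemma \ref{apr}(b,c), the mean oscillation of $\Psi$ on $3\mathbb B$ is at most a power of $\log n$, up to negligible probability. Also $\Delta\Psi=-n\Delta Q$ there. By interior estimates, $P_k\prec1$. So all derivatives of $\varrho_n$ are measures of local mass $\prec1$, and the claim follows.

Mollify at a scale $n^{-c}$ with a kernel that has many vanishing moments. This shows that a weak bound $O(n^{-a})$, for functions whose derivatives are all $O(n)$, implies the bound $O(n^{-a+1/100})$ in each $C^l_{\rm loc}$.

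Apply this first for $Q=|z|^2$, to the differences of $\varrho_n$ over dyadic ranges of $n$. It shows that $\varrho_n$ converges smoothly to a function $\varrho(X)$. Applied again, it shows that $\sqrt n(\varrho_n-\varrho)$ converges smoothly to a function $c(X)$. These two functions represent $\bE$ and $\bC$ on one-particle observables. For general $Q$, \eqref{final} now gives, locally uniformly,
\[
\varrho_n(\xi)=\varrho(X)+n^{-1/2}\big(\kappa_g\,c(X)-\tfrac b8J\varrho'(X)\big)+o(n^{-1/2}).
\]

It remains to return to the coordinate $z$. Since $F$ straightens the boundary, $\dn\log|F'|=-\kappa$. Put $N=n\Delta Q(z_0)$. At $z=z_0+s\nu/\sqrt N$, up to $O(1/n)$,
\[
X=s-\frac{\kappa s^2}{2\sqrt N},\qquad\frac{|F'|^2}{\Delta Q(z_0)}=1-\frac{2\kappa s}{\sqrt N}.
\]
Put $e(s)=2s\varrho(s)+\frac12s^2\varrho'(s)$. Then
\[
R_n(z)=N\varrho(s)+\sqrt N\Big(\big(\kappa+\tfrac12\dn L\big)(c-e)(s)+\tfrac12\dn L\;e(s)+\tfrac b8\dn(L-L^S)\,\varrho'(s)\Big)+o(\sqrt n).
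\]
Take $s=t/\sqrt2$, $\rho_\beta(t)=\varrho(s)$ and $C_\beta(t)=(c-e)(s)$. This is Theorem \ref{main}. \qed

\end{document}
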